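\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\hh}{\mathfrak h}

\begin{document}

\title[Multiparameter singular Radon transforms]{Multiparameter singular Radon transforms along polynomial hypersurfaces: sharp endpoint bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the endpoint behaviour of the $n$-parameter maximal function and the multiple Hilbert transform over the class of hypersurfaces $(t,P(t))$, where $P$ is a real polynomial divisible by $t_1\cdots t_n$. The maximal function is of weak type $L(\log L)^{n-1}\log\log L$, uniformly in the coefficients of $P$. The Hilbert transforms satisfy the same uniform bound precisely when they are uniformly bounded on $L^2$.

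The double logarithm is necessary: for every $n\ge2$ we exhibit a monomial for which the Orlicz function is optimal, for both operators and already on characteristic functions.
\end{abstract}

\maketitle

\section{Introduction}

Two operators are naturally attached to the graph of a real polynomial $P$ in $n$ variables when each variable is given its own scale. Writing $x=(x',x_{n+1})\in\R^{n+1}$, they are the maximal function
$$
\cM_Pf(x)=\sup_{r_1,\dots,r_n>0}\frac1{r_1\cdots r_n}\int_{|t_i|\le r_i}|f(x'-t,x_{n+1}-P(t))|\,dt
$$
and the multiple Hilbert transform
$$
\cH_Pf(x)=p.v.\int_{\R^n}f(x'-t,x_{n+1}-P(t))\,\frac{dt}{t_1\cdots t_n}.
$$
For the parabola ($n=1$, $P(t)=t^2$) their behaviour near $L^1$ has a long history. Christ and Stein \cite{CS} obtained a local weak type $L\log L$ bound, and Christ \cite{C} a bound from the parabolic Hardy space to $L^{1,\infty}$. Seeger, Tao and Wright \cite{STW} reached weak type $L\log\log L$, for the one parameter dilates of any compact hypersurface whose Gaussian curvature does not vanish to infinite order. Very recently Hu, Shi and Zhou \cite{HSZ} showed that the Hilbert transform along the parabola is not of weak type $(1,1)$.

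For $n\ge2$ there is an extensive $L^p$ theory; see \cite{NW}, \cite{CSS}, \cite{RS}, \cite{CWW} and \cite{St}. Bakas, Latorre, Rinc\'on Mart\'inez and Wright \cite{BLRW} drew attention to the endpoint problem. As a first step they studied, on the rectangular Hardy space, the oscillatory operators with kernels $e^{iP(t)}/t_1t_2$, which arise from a Fourier transform in the last variable. For the Radon transforms themselves we know of no sharp endpoint result in the presence of curvature.

The flat case $P=0$ sets the benchmark $L(\log L)^{n-1}$ of Jessen, Marcinkiewicz and Zygmund \cite{JMZ}. A curved surface brings two difficulties. The measures are singular, and the boxes which enclose them have $n+1$ varying sides, the last being a function of the others. Averages over such boxes are the subject of a conjecture of Zygmund. That they are of weak type $L(\log L)^{n-1}$ was shown by C\'ordoba \cite{Co} for $n=2$ and only recently for all $n$ by Martikainen \cite{M}, following an approach of Rey \cite{R}. We will see that the two difficulties together cost exactly one double logarithm, whatever the number of parameters.

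As in \cite{BLRW} we allow arbitrary dyadic truncations. Fix an even $\phi\in C_0^\infty(\R)$, $\phi\ge0$, supported in $\{1/2\le|s|\le2\}$, with $\sum_{k\in\Z}\phi(2^{-k}s)=1$ for $s\neq0$. For $j\in\Z^n$ and finite $\cF\subset\Z^n$ set
$$
\langle\nu_j,g\rangle=\int_{\R^n}g(t,P(t))\prod_{i=1}^n\frac{\phi(2^{-j_i}t_i)}{t_i}\,dt,
\qquad \cH_{P,\cF}f=\sum_{j\in\cF}\nu_j*f .
$$
Given a finite set $\Delta$ of multi-indices, $\cV_\Delta$ is the real span of the monomials $t^\alpha$, $\alpha\in\Delta$.

\medskip
\noindent{\bf Ricci--Stein Theorem} (\cite{RS}; see also \cite{BLRW}). {\it The operators $\cH_{P,\cF}$ are bounded on $L^2$, uniformly in $P\in\cV_\Delta$ and $\cF$, exactly when}
\begin{equation}\label{parity}
\text{\it no $\alpha\in\Delta$ has more than one odd entry.}
\end{equation}

We take $\Delta\subset\mathbb N^n$, where $\mathbb N=\{1,2,\dots\}$, so that $P$ is divisible by $t_1\cdots t_n$. For $n\ge2$ this is precisely the condition that the graph of every nonzero member of $\cV_\Delta$ satisfies the curvature hypothesis of \cite{STW}. Indeed, a monomial which omits a variable defines a cylinder, and the converse is checked in the proof of Lemma \ref{kernels}. Put
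$$
\Phi_0(s)=s\log^{n-1}(e+s),\qquad \Phi(s)=\Phi_0(s)\log\log(e^e+s).
$$

\begin{theorem}\label{main}
Let $n\ge2$ and let $\Delta\subset\mathbb N^n$ be finite. Consider the inequality
\begin{equation}\label{weak}
|\{x\in\R^{n+1}:|Tf(x)|>\lambda\}|\le C_\Delta\int_{\R^{n+1}}\Phi\Bigl(\frac{|f(x)|}\lambda\Bigr)dx,\qquad\lambda>0 .
\end{equation}
\begin{itemize}
\item[(a)] It holds for $T=\cM_P$, uniformly in $P\in\cV_\Delta$.
\item[(b)] It holds for $T=\cH_{P,\cF}$, uniformly in $P\in\cV_\Delta$ and $\cF$, if and only if \eqref{parity} holds.
\end{itemize}
\end{theorem}

\begin{theorem}\label{sharp}
Let $n\ge2$ and $P(t)=t_1^3t_2^2\cdots t_n^2$. There are numbers $\lambda_N\to0$, sets $E_N$ of finite positive measure and finite sets $\cF_N$ such that
$$
|\{|T1_{E_N}|>\lambda_N\}|\ge c_n\,\Phi(1/\lambda_N)\,|E_N|
$$
for both $T=\cM_P$ and $T=\cH_{P,\cF_N}$. Hence in neither part of Theorem \ref{main} can $\Phi$ be replaced by a function which is $o(\Phi)$ at infinity.
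\end{theorem}

By Fatou's lemma the bound in (b) passes to the principal value. Testing it on $g(x')e^{-ix_{n+1}}1_{|x_{n+1}|\le R}$ and letting $R\to\infty$ transfers it to the oscillatory operators with kernels $e^{iP(t)}/t_1\cdots t_n$. The necessity of \eqref{parity} is just as quick. Testing \eqref{weak} on $e^{ix\cdot\xi}1_{|x|\le R}$ bounds the multiplier of $\cH_{P,\cF}$ uniformly, and the Ricci--Stein Theorem applies.

Part (a) and the usual density argument give strong differentiation along hypersurfaces. For the saddle $(s,t,st)$, for instance, it holds in $L\log L\log\log L$.

\begin{corollary}
If $t_1\cdots t_n$ divides $P$ and $\Phi(|f|)$ is locally integrable, then for almost every $x$ the mean of $f(x'-t,x_{n+1}-P(t))$ over $t\in\prod[0,r_i]$ tends to $f(x)$ as $\max r_i\to0$.
\end{corollary}

For an individual polynomial in two variables without constant or linear terms, Carbery, Wainger and Wright \cite{CWW} proved that the local double Hilbert transform is bounded on $L^p$, $1<p<\infty$, exactly when each vertex of the Newton polygon has an even entry. Our proof also works under their condition.

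\begin{theorem}\label{local}
Let $n=2$ and let $t_1t_2$ divide $P$. If every vertex of the Newton polygon of $P$ has an even entry, then \eqref{weak} holds for all $\cH_{P,\cF}$ with $\cF\subset\{j_1,j_2\le0\}$, with a constant depending only on $P$.
\end{theorem}

We do not treat polynomials in which some monomial omits a variable. Nor do we know whether the double logarithm is needed for every $P$ in our class, for example for $\cM_{t_1t_2}$.

The proof of Theorem \ref{main} takes from \cite{C} and \cite{STW} the idea of dividing $f$, at each scale, into three parts. These are handled by an exceptional set, by an $L^1$ bound and by an $L^2$ bound. In several parameters there is no Calder\'on--Zygmund decomposition to tell us which scales matter. We replace it by a count of the scales at which $f$ concentrates (Lemma \ref{lines}) and by a localised square function estimate in which the function may vary with the scale (Proposition \ref{square}). For $f$ of height $2^N$, the scales which need the $L^1$ bound lie essentially on $O(N^{n-1})$ lines, with $O(\log N)$ of them on each line.

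\medskip
\noindent{\bf Notation.} We write $X\lesssim Y$ or $X=O(Y)$ when $|X|\le CY$, with $C$ depending only on $\Delta$ and on parameters which will be fixed in terms of $\Delta$. The $e_i$ are the coordinate vectors, $\mathbf 1=(1,\dots,1)$ and $[n]=\{1,\dots,n\}$. Inequalities between vectors are meant coordinatewise, and $a_I=(a_i)_{i\in I}$. The strong maximal operator on $\R^{n+1}$ is $M_s$.

\section{Failure of any smaller Orlicz bound}

Here we prove Theorem \ref{sharp}. We need a planar set whose projections have a prescribed density, varying with the direction. As in \cite{HSZ}, where a random set is used, the density is pinned down by a support bound together with a second moment bound. Our set is a deterministic variant of the Kakeya construction of Keich \cite{K}.

For $N$ large and $\varepsilon\in\{0,1\}^N$ let $z_\varepsilon=\sum_m\varepsilon_m2^{-m}$ and $s_\varepsilon=\sum_m\varepsilon_m2^{-m}m^{-2}$. Let $\rho_u$ be the sum of the characteristic functions of the $2^N$ intervals $z_\varepsilon-us_\varepsilon+[0,2^{-N}]$.

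\begin{lemma}\label{planar}
There is $c>0$ such that, for each integer $K\in[\sqrt N,N/4]$,
$$
|\{(u,z):K^2\le u<4K^2,\ \rho_u(z)\ge cK\}|\ge cK .
$$
\end{lemma}

\begin{proof}
Since $\int\rho_u=1$, by the Cauchy--Schwarz inequality it is enough to prove that
\begin{equation}\label{two}
|\operatorname{supp}\rho_u|\lesssim K^{-1}\quad(K^2\le u<4K^2),\qquad\int_{K^2}^{4K^2}\!\!\int\rho_u^2\,dz\,du\lesssim K^3 .
\end{equation}
Let $k=\lfloor\sqrt u\rfloor$. The intervals with given $\varepsilon_1,\dots,\varepsilon_k$ lie in a single interval of length $2^{-N}+\sum_{m>k}2^{-m}(1-k^2/m^2)\lesssim2^{-k}/k$. This gives the first bound.

For the second, take $\varepsilon,\varepsilon'$ which first differ at digit $m$, with $Z=z_\varepsilon-z_{\varepsilon'}=r2^{-N}>0$, and put $S=s_\varepsilon-s_{\varepsilon'}$. Let $Z_i$ be the contribution of the first $i$ digits to $Z$. For $i\ge m$ we have $|Z-Z_i|\le2^{-i}\le Z_i$, and summation by parts gives $S=\sum_{i\ge m}(i^{-2}-(i+1)^{-2})Z_i$. Therefore
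$$
\frac Z{2m^2}\le S\le\frac Z{m^2}+\frac{2^{2-m}}{m^3}.
$$
The two intervals overlap in length $(2^{-N}-|Z-uS|)_+$, whose integral in $u$ is at most $2^{-2N}/S$. There are at most $2^{m-1}r$ pairs with given $(m,r)$, so together they contribute $O(m^22^{m-N})$ to \eqref{two}.

As $r\le2^{N-m+1}$, the terms with $m\le4K$ contribute $O(K^3)$. If $m>4K$ and $r\ge2$, an overlap forces $Z\le Z/2+Z/4+16K^22^{-m}m^{-3}$, that is, $r\lesssim K^2m^{-3}2^{N-m}$. These terms contribute $O(K^2\log N)=O(K^3)$. The $O(2^N)$ pairs with $r=1$ or $\varepsilon=\varepsilon'$ contribute $O(K^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\delta=2^{-C_nN}$ with $C_n$ large, and let $E$ be the union over $\varepsilon$ of the boxes
$$
|y_1-\delta s_\varepsilon|\le\delta^2,\qquad|y_2|,\dots,|y_n|\le\delta^2,\qquad|y_{n+1}-\delta z_\varepsilon|\le2^{1-N}\delta .
$$
They have bounded overlap and $|E|\sim\delta^{2n+1}$. Introduce
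$$
u=\partial_1P(x')=3(x_1\cdots x_n)^2,\qquad z=(x_{n+1}-P(x'))/\delta .
$$
Consider those $x$ with $x_1>0$, $x_2,\dots,x_n\in[1,2^N]$ and $(u,z)$ in the set of Lemma \ref{planar}. They satisfy $2^{-nN}\le x_i\le2^N$ for $i\le n$. By Taylor's formula, for $y$ in the box indexed by $\varepsilon$,
$$
|P(x'-y')-P(x')+\delta us_\varepsilon|\le2^{O(N)}\delta^2\le2^{-N}\delta .
$$
Hence $\int1_E(x'-t,x_{n+1}-P(t))\,dt\gtrsim\delta^{2n}\rho_u(z)\gtrsim\delta^{2n}K$. Only points with $x_i/2\le t_i\le2x_i$ contribute to this integral, and there $1/t_1\cdots t_n$ is positive and comparable to $1/K$. Thus $\cM_P1_E(x)$ exceeds $\lambda=c'\delta^{2n}$, and so does $\cH_{P,\cF}1_E(x)$ for $\cF$ large enough.

Since $dx\sim\delta K^{-1}dz\,du\prod_{i=2}^ndx_i/x_i$, these $x$ form a set of measure $\gtrsim\delta N^{n-1}$. The sets belonging to different powers of two $K\in[\sqrt N,N/4]$ are disjoint. Their total measure is $\gtrsim\delta N^{n-1}\log N\sim\Phi(1/\lambda)|E|$.
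\end{proof}

\section{A dyadic formulation and some preliminaries}

Fix $P=\sum c_\alpha t^\alpha\in\cV_\Delta$. Let $\mu_j=|\nu_j|$, so that $\cM_Pf\lesssim\sup_j\mu_j*|f|$. By homogeneity and approximation, Theorem \ref{main} reduces to the following statement. Let $f\ge0$ be bounded with compact support, let $\cE=\int\Phi(f)>0$ and let $\cF$ be finite. Then
\begin{equation}\label{goal}
\Bigl|\Bigl\{\sup_{j\in\cF}\mu_j*f>C\Bigr\}\Bigr|\lesssim\cE
\quad\text{and, under \eqref{parity},}\quad
\Bigl|\Bigl\{\Bigl|\sum_{j\in\cF}\nu_j*f\Bigr|>C\Bigr\}\Bigr|\lesssim\cE .
\end{equation}
We keep this $f$ from now on. By continuity in the coefficients we may assume $P\ne0$.

Let $d=\max_\Delta|\alpha|$, $\Delta_P=\{\alpha:c_\alpha\ne0\}$ and $\gamma_\alpha=\lceil\log_2|c_\alpha|\rceil$. Put
$$
h(j)=\max_{\alpha\in\Delta_P}(\gamma_\alpha+\alpha\cdot j),\qquad\bar j=(j,h(j)),\qquad P_j(t)=2^{-h(j)}P(2^{j_1}t_1,\dots,2^{j_n}t_n).
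$$
The largest coefficient of $P_j$ has modulus in $(1/2,1]$. Because $\Delta\subset\mathbb N^n$,
\begin{equation}\label{slope}
1\le h(j+e_i)-h(j)\le d .
\end{equation}
No other property of $h$ is used in this section. A translate $\{\bar j+m\}$ of the graph of $h$ is again the graph of a function satisfying \eqref{slope}, so we may take $m=0$ in the proofs of Proposition \ref{square} and Lemma \ref{boxes} below.

A \emph{box of scale} $a\in\Z^{n+1}$ is an axis-parallel box with sides $2^{a_i}$. Let $E^i_k$ be the average in $x_i$ over dyadic intervals of length $2^k$, and let $D^i_k=E^i_{k-1}-E^i_k$. For $I\subset[n+1]$ put
$$
E_a^I=\prod_{i\in I}E^i_{a_i},\qquad D_a^I=\prod_{i\in I}D^i_{a_i},\qquad D_{I,a}=D^I_aE_a^{I^c}.
$$
We omit the superscript when $I=[n+1]$. Thus $E_a=\sum_{b\ge a+\mathbf 1}D_b$ on $L^2$. We also write $E_{j,l}=E_{\bar j-l\mathbf 1}$.

We begin with three one parameter inequalities, proved by a convexity argument of Bellman function type.

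\begin{lemma}\label{bellman}
Let $\E_t$, $t\in\Z$, be the conditional expectations for nested partitions of a Euclidean space, each atom at level $t$ splitting into at most $q$ atoms of equal measure at level $t-1$. Write $d_t=\E_{t-1}-\E_t$. Let $g\in L^2$ be real and let $w$ lie between two positive constants. The following hold with constants depending only on $q$.
\begin{itemize}
\item[(a)] $\sum_t\int|d_tg|^2(\E_tw)^{\epsilon-1}\lesssim\epsilon^{-1}\int g^2w^{\epsilon-1}$ for $0<\epsilon\le1/2$.
\item[(b)] $\sum_t\int_{\{\E_tw\le2\}}|d_tg|^2\lesssim\int g^2/w$ if $w\ge1$.
\item[(c)] $\sum_t\int_{\{\E_tu_t\le\lambda\}}|d_tu_t|^2\lesssim\lambda\sum_t\|u_t-u_{t+1}\|_1$ if $0\le u_t\in L^1$ and $u_t=0$ for large $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\omega$ be smooth, positive, increasing and concave on $(0,\infty)$. On an atom at level $t$, write $\langle\cdot\rangle$ for the mean. Let $g_0,w_0$ be the means of $g,w$, and let $g_1=\E_{t-1}g$ and $w_1=\E_{t-1}w\le qw_0$. With $\omega_k=\omega(w_k)$ and $r=g_0/\omega_0$,
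\begin{equation}\label{identity}
\Bigl\langle\frac{g_1^2}{\omega_1}\Bigr\rangle-\frac{g_0^2}{\omega_0}=\Bigl\langle\frac{(g_1-r\omega_1)^2}{\omega_1}\Bigr\rangle+r^2\langle\omega_0-\omega_1\rangle\ge0 .
\end{equation}
The same identity with $g,w$ in place of $g_1,w_1$ shows that averaging decreases $\int g^2/\omega(w)$. So the left sides of \eqref{identity}, integrated and summed over $t$, telescope to at most this integral.

Suppose that $-\omega''\ge\kappa\omega_0/w_0^2$ on $(0,qw_0]$, where $0<\kappa\le1$. Taylor's formula and the inequality $|\omega_1/\omega_0-1|\le|w_1/w_0-1|$ give $\langle\omega_0-\omega_1\rangle\ge\kappa\langle(\omega_1-\omega_0)^2\rangle/(2\omega_0)$. Now $g_1-g_0=(g_1-r\omega_1)+r(\omega_1-\omega_0)$ and $\omega_1\le q\omega_0$. Hence \eqref{identity} is at least $\kappa\langle(g_1-g_0)^2\rangle/(4q\omega_0)$. For (a) take $\omega(s)=s^{1-\epsilon}$ and $\kappa\sim\epsilon$. For (b) take $\omega(s)=s+\sqrt s$, with $\kappa\sim1$ on the atoms where $w_0\le2$.

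For (c), let $\beta(s)=s^2$ on $[0,q\lambda]$, continued along its tangent line. By convexity the $t$-th term is at most $\int\beta(\E_{t-1}u_t)-\int\beta(\E_tu_t)$. Sum by parts over $t\ge t_0$, using $|\beta'|\le2q\lambda$ and $\|u_{t_0}\|_1\le\sum_t\|u_t-u_{t+1}\|_1$.
\end{proof}

We say that $\cJ\subset\Z^n$ is \emph{$I$-separated} if $j\mapsto\bar j_I$ is injective on $\cJ$. By \eqref{slope} this is automatic when $|I|\ge n$.

\begin{proposition}\label{square}
Let $0\le u_j\le f$ for $j\in\Z^n$, and suppose that for each $j$ and $i$ we have $u_{j+ke_i}=0$ when $k$ is large. Let $I\ne\emptyset$, let $\cJ$ be $I$-separated, and let $m\in\Z^{n+1}$ and $\lambda\ge1$. Then
$$
\sum_{j\in\cJ}\int_{\{E_{\bar j+m}f\le\lambda\}}|D_{I,\bar j+m}(f-u_j)|^2\lesssim\lambda\Bigl(\int\Phi_0(f)+\sum_{i\le n}\sum_{j\in\Z^n}\|u_j-u_{j+e_i}\|_1\Bigr).
$$
\end{proposition}

\begin{proof}
We first show that for any set $J$ of at most $n-1$ coordinates,
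\begin{equation}\label{ratio}
\sum_{a\in\Z^J}\int\frac{|D^J_af|^2}{1+E^J_af}\lesssim\int\Phi_0(f).
\end{equation}
For $k\ge1$ let $g_k=f1_{\{2^{k-1}\le1+f<2^k\}}$, $w_k=2^{-k}+g_k$ and $\epsilon=1/(2k)$. The $\epsilon$-th power of $w_k$, or of any of its averages, is comparable to $1$. Applying Lemma \ref{bellman}(a) once in each variable of $J$ gives
$$
\sum_a\int\frac{|D^J_ag_k|^2}{E_a^Jw_k}\lesssim k^{|J|}\int\frac{g_k^2}{w_k}\le k^{|J|}\int g_k .
$$
Since $\sum g_k=f$ and $\sum w_k=1+f$, the Cauchy--Schwarz inequality in $k$ yields \eqref{ratio}.

We estimate the contributions of $f$ and of $u_j$ separately. For $f$ we may take $\lambda=1$, after replacing $f$ by $f/\lambda$. If $|I|\le n-1$, the joint convexity of $g^2/w$ lets us remove the averages $E^{I^c}$ from $\int|D_{I,\bar j}f|^2/(1+E_{\bar j}f)$, and \eqref{ratio} applies with $J=I$.

If $|I|\ge n$, choose $i\le n$ such that $J=[n]\setminus\{i\}\subset I$ and $I$ meets $\{i,n+1\}$. Fix $j_J$ and $x_J$, and let $t=j_i$ vary. By \eqref{slope}, Lemma \ref{bellman} applies to $\E_t=E^i_tE^{n+1}_{h(j)}$ in the $(x_i,x_{n+1})$ plane. Let $g=D^J_jf$ and $w=1+E^J_jf$. On an atom at level $t$, the function $D_{I,\bar j}f$ is the projection of $d_tg$ on one Haar function. So Lemma \ref{bellman}(b) bounds the sum over $t$ by $C\int g^2/w$. Now integrate in $x_J$ and sum over $j_J$ by \eqref{ratio}.

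For $u_j$, choose any $i\le n$ such that $I$ meets $\{i,n+1\}$, and define $J$ and $\E_t$ as before. Put $v_t=E^J_{j-\mathbf 1}u_j$. On a dyadic box of scale $\bar j$, the function $D_{I,\bar j}u_j$ is an orthogonal projection of $d_tv_t$. Also $\E_tv_t\le2^{n-1}E_{\bar j}f$. Lemma \ref{bellman}(c) completes the proof.
\end{proof}

The next lemma is a case of the theorems of C\'ordoba \cite{Co} and Martikainen \cite{M}. We include a short derivation from Proposition \ref{square}.

\begin{lemma}\label{boxes}
Let $m\in\Z^{n+1}$ and $\lambda,r\ge1$. Consider all boxes with a scale of the form $\bar j+m$ on which the mean of $f$ exceeds $\lambda$. The union of their concentric $r$-fold dilates has measure $O(r^{2n+2}\lambda^{-1}\int\Phi_0(f))$.
\end{lemma}

\begin{proof}
Let $Mf=\sup_jE_{\bar j}f$. Write $f=g_1+g_2$, where $g_1$ is the sum of those $D_af$ with $a_{n+1}>h(a')$. Then $E_{\bar j}g_1=E_j^{[n]}g_1$. If $h(j)<a_{n+1}\le h(a')$, then $a'\le j$ is impossible. Hence $\prod_{i\le n}(\mathrm{Id}-E^i_{j_i})E^{n+1}_{h(j)}g_2=0$, and expanding the product gives
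\begin{equation}\label{expand}
E_{\bar j}f=E_j^{[n]}g_1+\sum_{J\subsetneq[n]}\pm E_{\bar j}^{J\cup\{n+1\}}g_2 .
\end{equation}

For $I=[n]$ we have $g_1=\sum_jD_{I,\bar j}f$. For $I=[n+1]\setminus\{i\}$ with $i\le n$ we have $g_2=\sum_{a_I}D_{I,a}f$, where $a_i$ is the largest integer for which $h(a')<a_{n+1}$. In both expansions $0\le a_{n+1}-h(a')\le d$. So $E_af>C$ implies $Mf>2$, if $C$ is large enough.

Delete from each term $D_{I,a}f$ its restriction to $\{E_af>C\}$. The remaining terms are still orthogonal. By Proposition \ref{square} with $u_j=0$, their sum $g_I$ satisfies $\|g_I\|_2^2\lesssim\int\Phi_0(f)$. A dyadic average in variables belonging to $I$ either preserves or annihilates each deleted term. Thus \eqref{expand} gives $Mf\lesssim\sum_IM_sg_I$ almost everywhere on $\{Mf\le2\}$, and so $|\{1<Mf\le2\}|\lesssim\int\Phi_0(f)$. Apply this to $2^{-k}f/\lambda$ and sum over $k\ge0$ to obtain $|\{Mf>\lambda\}|\lesssim\int\Phi_0(f/\lambda)$ for all $\lambda>0$.

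Finally, each box in the statement meets a dyadic box of the same scale contained in $G=\{Mf>2^{-n-1}\lambda\}$. So $M_s1_G\gtrsim r^{-n-1}$ on its dilate, and we use the $L^2$ bound for $M_s$.
\end{proof}

Our last preliminary result locates the scales at which $f$ can be highly concentrated. Let $\Psi(s)=s^{n-1}\log(e+s)$ and $w=1+f$. We will use twice that, for a function $Z$ with values in $\{0,1,2,\dots\}$ and a fixed $c>0$,
\begin{equation}\label{young}
\int_{\{Z\ge1\}}e^{cZ}\lesssim\cE\quad\Longrightarrow\quad\int w\,\Psi(Z)\lesssim\cE .
\end{equation}
Indeed, where $w\le e^{cZ/2}$ we have $w\Psi(Z)\lesssim e^{cZ}$. Where $w>e^{cZ/2}$ and $Z\ge1$ we have $f\gtrsim1$ and $w\Psi(Z)\lesssim\Phi(f)$.

\begin{lemma}\label{lines}
There are sets $T_j\subset\R^{n+1}$ and a function $N$ with $\int f\,\Psi(N)\lesssim\cE$ such that:
\begin{itemize}
\item[(a)] for almost every $y$, the set $\{j:y\in T_j\}$ is covered by $nN(y)^{n-1}$ lines parallel to the coordinate axes;
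\item[(b)] $E_{j,l}(f1_{T_j^c})\lesssim2^{(n-3/4)l}E_{\bar j}w$ for all $j$ and all $l\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\le n$ and $a\in\Z$, let $X^i_a$ be the set where $E^i_{a-l}w>2^{l/8}E^i_aw$ for some $l\ge1$.

Fix $i$ and freeze the other variables. Call a dyadic interval $Q$ unbalanced if the mean of $w$ on one of its halves exceeds $2^{1/16}\langle w\rangle_Q$. Let $Z(y)$ count the unbalanced intervals containing $y_i$. If $y\in X^i_a$, then for some $l$ at least $l/16$ of the dyadic intervals containing $y_i$ with lengths $2^{a-l+1},\dots,2^a$ are unbalanced. The Hardy--Littlewood weak type inequality on $\Z$ gives $\sum_a1_{X_a^i}\lesssim Z$.

If $Q$ is unbalanced, then $\langle f\rangle_Q\gtrsim1$, because $w\ge1$ on its lighter half. Moreover, by strict concavity, the average of $\langle w\rangle^{1/2}$ over the two halves is at most $e^{-c}\langle w\rangle_Q^{1/2}$. For any other interval it is at most $\langle w\rangle_Q^{1/2}$. Iterating downwards from a maximal unbalanced interval $Q$ and using $w\ge1$, we get
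$$
\int_Qe^{cZ}\le|Q|\langle w\rangle_Q^{1/2}\lesssim\int_Qf .
$$
Now \eqref{young} shows that $\int w\,\Psi(\sum_{i,a}1_{X_a^i})\lesssim\cE$.

Let $M^kg=\sup_bE^k_b(w|g|)/E^k_bw$, a Doob maximal operator for the measure $w\,dx$. Set
$$
\widetilde X_a^i=X^i_a\cup\bigcup_{k\le n}\{M^k1_{X^i_a}>1/2\},\qquad N=\sum_{i,a}1_{\widetilde X^i_a}.
$$
Doob maximal operators are bounded on $L^p(\ell^2)$, $1<p<\infty$, with constants depending only on $p$ (the martingale Fefferman--Stein inequality, \cite[Section 3.2]{HNVW}). The Marcinkiewicz argument between $p=3/2$ and $p=2n$ gives
$$
\int w\,\Psi\Bigl(\sum_a(M^kg_a)^2\Bigr)\lesssim\int w\,\Psi\Bigl(\sum_a|g_a|^2\Bigr).
$$
Taking $g_a=1_{X^i_a}$, we find that $\int w\,\Psi(N)\lesssim\cE$.

Let $T_j$ consist of the points which belong to $\widetilde X^i_{j_i}$ for at least $n-1$ values of $i$. Then (a) is clear. The complement of $T_j$ is the union, over $i\ne k$, of the sets $G=(\widetilde X^i_{j_i}\cup\widetilde X^k_{j_k})^c$. On a dyadic interval of length $2^{j_k-l}$ in the direction $e_k$ which meets $G$, the definitions give
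$$
E^k_{j_k-l}(w1_G)\le2^{l/8}E^k_{j_k}w\le2^{1+l/8}E^k_{j_k}\bigl(w1_{(X^i_{j_i})^c}\bigr).
$$
On the other intervals the left side vanishes. Similarly $E^i_{j_i-l}(w1_{(X^i_{j_i})^c})\le2^{l/8}E^i_{j_i}w$. Hence
$$
E^i_{j_i-l}E^k_{j_k-l}(w1_G)\le2^{1+l/4}E^i_{j_i}E^k_{j_k}w .
$$
Each of the remaining $n-1$ variables costs at most a factor $2^l$, and (b) follows.
\end{proof}

\section{Proof of Theorem \ref{main} -- removing the concentrated part}

A large constant $B$, and after it a large integer $l_0$, will be fixed at the end of the proof. Put
$$
\Omega_j=\bigcup_{k\ge j}\{E_{\bar k}f>1\},\qquad\tau_{j,l}=2^{-nl}E_{j,l}f .
$$
The set $\Omega_j$ is a union of dyadic boxes of scale $\bar j$ and decreases as $j$ increases. By Lemma \ref{boxes}, $\Omega=\bigcup\Omega_j$ has measure $O(\cE)$. The quantity $\tau_{j,l}$ plays the role of the thickness in \cite{STW}. For $l\ge l_0$ let
$$
U_{j,l}=\{\tau_{j,l}>l^{-B}\}\setminus\Omega_j,\qquad S_{j,l}=\{\tau_{j,l}>l^3\}\setminus\Omega_j .
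$$
Let $U_j=\bigcup_lU_{j,l}$, $S_j=\bigcup_lS_{j,l}$ and $u_j=f1_{U_j}$. Since $f$ is bounded, only finitely many $l$ occur. Since $f$ is integrable, $u_{j+ke_i}=0$ for large $k$.

\begin{proposition}\label{stopping}
If $l_0$ is large enough in terms of $B$ and $\Delta$, then
\begin{align*}
&\text{\rm(a)}\ \ \sum_j\int_{U_{j,l}}f\lesssim l\,\cE, &&\text{\rm(b)}\ \ \sum_j\int_{U_j\setminus S_j}f\lesssim\cE,\\
&\text{\rm(c)}\ \ \sum_{j,l}2^{nl}|S_{j,l}|\lesssim\cE, &&\text{\rm(d)}\ \ \sum_{i,j}\|u_j-u_{j+e_i}\|_1\lesssim\cE .
\end{align*}
\end{proposition}

\begin{proof}
On each dyadic box of scale $\bar j-l\mathbf 1$ in $U_{j,l}$ we have $E_{\bar j}w\le2$ and $E_{j,l}f>2^{nl}l^{-B}$. So Lemma \ref{lines}(b) gives
\begin{equation}\label{typical}
\int_{U_{j,l}\setminus T_j}f\le2^{-l/2}\int_{U_{j,l}}f .
\end{equation}

We next follow a point $y\in U_{j,l}$ along a line of scales. Fix $i\le n$, and for $k\ge0$ put
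$$
j(k)=j-ke_i,\qquad l(k)=l-h(j)+h(j(k))\in[l-dk,\,l-k].
$$
If $R$ is the dyadic box of scale $\bar j-l\mathbf 1$ containing $y$, then
$$
\tau_{j,l}(y)=2^{-(j_1+\dots+j_n)}\,2^{l-h(j)}\int_Rf .
$$
When $(j,l)$ is replaced by $(j(k),l(k))$, the difference $l-h(j)$ is unchanged and $R$ can only grow. Therefore
\begin{equation}\label{mono}
\tau_{j(k),l(k)}(y)\ge2^k\tau_{j,l}(y)>2^kl^{-B}.
\end{equation}
Let $k_0$ be the largest $k$ with $l(k)\ge0$. Then $l(k_0)<d$ and $l/d-1<k_0\le l$, so
$$
E_{j(k_0),0}f(y)\ge2^{-l(k_0)}\tau_{j(k_0),l(k_0)}(y)\ge2^{l/d-1-d}\,l^{-B}>1 .
$$
Consequently
\begin{equation}\label{enter}
y\in\Omega_{j(k)}\quad\text{for all }k\ge k_0 .
\end{equation}

By \eqref{enter}, an axis-parallel line contains at most $l$ points $j$ with $y\in U_{j,l}$. Hence \eqref{typical} and Lemma \ref{lines}(a) give
$$
\sum_j\int_{U_{j,l}}f\le2\sum_j\int_{U_{j,l}\cap T_j}f\lesssim l\int fN^{n-1}\lesssim l\,\cE .
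$$
This is (a). It implies (c), since $2^{nl}|S_{j,l}|\le l^{-3}\int_{U_{j,l}}f$.

For (b), let $l^*(y)$ be the largest $l$ such that $y\in\bigcup_jU_{j,l}$, or $0$ if there is none. Lemma \ref{boxes} gives $|\{l^*=l\}|\lesssim2^{-l}\cE$ for $l\ge1$. So $\int f\,\Psi(l^*)\lesssim\cE$ by \eqref{young}.

Suppose that $y\in U_{j,l}$ and also $y\in U_{j(k)}\setminus S_{j(k)}$. By \eqref{enter} we have $l(k)\ge0$. If $l(k)\ge l_0$, the left side of \eqref{mono} is at most $l^3$. Otherwise it is at most $2^{l_0}$, because $y\notin\Omega_{j(k)}$. In either case $k\lesssim\log l$. Thus an axis-parallel line contains $O(\log(e+l^*(y)))$ points $j$ with $y\in U_j\setminus S_j$. By \eqref{typical}, part (a) and Lemma \ref{lines},
$$
\sum_j\int_{U_j\setminus S_j}f\lesssim\int fN^{n-1}\log(e+l^*)+\sum_l2^{-l/2}\,l\,\cE\lesssim\cE ,
$$
where we used $N^{n-1}\log(e+l^*)\le\Psi(N)+\Psi(l^*)$. This step is the source of the double logarithm.

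For (d), recall that $1_{U_j}(y)$ eventually vanishes along each line, so it jumps upwards no more often than downwards. It is therefore enough to bound $\sum_j\int_{U_j\setminus U_{j+e_i}}f$. In view of (b) and (c), we need only show that
$$
\int_{S_{j,l}\setminus U_{j+e_i}}f\lesssim2^{nl}|S_{j,l}| .
$$
Let $l'=l+h(j+e_i)-h(j)\in[l+1,l+d]$. The set $S_{j,l}$ misses $\Omega_{j+e_i}$ and is a union of dyadic boxes of scale $\overline{j+e_i}-l'\mathbf 1$. On any of these boxes which is not contained in $U_{j+e_i}$, the mean of $f$ is at most $2^{nl'}$. The bound follows.
\end{proof}

The graph of $P_j$ over $[-2,2]^n$ is uniformly Lipschitz. Hence $|R+\operatorname{supp}\mu_j|\lesssim2^{nl}|R|$ for each box $R$ of scale $\bar j-l\mathbf 1$. By (c), the function $\sum_j\mu_j*(f1_{S_j})$ vanishes outside a set of measure $O(\cE)$. By (b), the function $\sum_j\mu_j*(f1_{U_j\setminus S_j})$ has integral $O(\cE)$. It remains to prove \eqref{goal} with $f$ replaced, in the $j$-th term, by
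$$
f_j=f-u_j .
$$

\section{Proof of Theorem \ref{main} -- the conclusion}

We treat the two operators together. Let $\sigma_j=\mu_j$ in the maximal case and $\sigma_j=\nu_j$ in the singular case. To add estimates with different exponents we use the norm
$$
\|g\|_*=\sup_{|E|=\cE}\frac1\cE\int_E|g| .
$$
It satisfies $\|g\|_*\le\cE^{-1/p}\|g\|_p$ for $1\le p\le\infty$, and $|\{|g|>\|g\|_*\}|\le\cE$. So we need an $O(1)$ bound in this norm, outside a set of measure $O(\cE)$.

\subsection*{A decomposition in frequency}
For a function $g$ of one variable write $g_k=2^{-k}g(2^{-k}\cdot)$. Let $\chi=1_{[0,1)}$, $\hh=1_{[0,1/2)}-1_{[1/2,1)}$ and $M=8n+12$. Choose $\varphi=\chi^{*4}*\varphi^\circ$, with $\varphi^\circ\in C_0^\infty$, such that $\widehat\varphi(\xi)=1+O(|\xi|^{M+2})$, and put $\psi=\varphi_{-1}-\varphi$.

Since $\chi=\chi_{-1}*\frac12(\delta_0+\delta_{1/2})$, the function $\psi$ is the convolution of $\chi_{-1}^{*4}$ with a $C_0^\infty$ function whose Fourier transform is $O(|\xi|^{M+2})$. That function is the second derivative of a $C^\infty_0$ function, and $(\chi_{-1}*\chi_{-1})'=4\hh$. Therefore
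$$
\varphi=\theta^0*\chi*\chi,\qquad\psi=\theta^1*\hh*\hh,\qquad\theta^0,\theta^1\in C_0^\infty,\qquad\widehat{\theta^1}(\xi)=O(|\xi|^M).
$$

For $b\in\Z^{n+1}$ let $\psi_b=\bigotimes_i\psi_{b_i}$. The series $\sum_b\widehat{\psi_b}=1$ converges absolutely and boundedly almost everywhere. The \emph{cell} $C(I,a)$ is the set of $b$ with $b_i=a_i$ for $i\in I$ and $b_i>a_i$ for $i\notin I$. As convolution operators on $L^2$,
$$
\sum_{b\in C(I,a)}\psi_b=\theta_{I,a}*\hh_{I,a}*\hh_{I,a}.
$$
Here $\theta_{I,a}$ and $\hh_{I,a}$ are tensor products, with factors $\theta^1_{a_i}$ and $\hh_{a_i}$ for $i\in I$, and $\theta^0_{a_i}$ and $\chi_{a_i}$ for $i\notin I$.

For $\beta\in\{e_1,\dots,e_n\}\cup\Delta_P$ define $x_\beta=x_\beta(j,b)$ by
$$
x_{e_i}=j_i-b_i,\qquad x_\alpha=\gamma_\alpha+\alpha\cdot j-b_{n+1}.
$$
Let $\mathcal A_{j,L}$ be the set of $b$ such that all $x_\beta\le L$, that is, $b\ge\bar j-L\mathbf 1$. In the singular case we require in addition that
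\begin{equation}\label{span}
\text{$\mathbf 1$ lies in the span modulo $2$ of $\{\beta:x_\beta\ge-L\}$.}
\end{equation}
These sets increase to $\Z^{n+1}$. The $L$-th shell is $\mathcal A_{j,L}\setminus\mathcal A_{j,L-1}$ if $L>l_0$, and $\mathcal A_{j,l_0}$ if $L=l_0$. Membership in it does not distinguish between values of $b_i$ larger than $\bar j_i+L$. So the shell is a disjoint union of cells $C(I,\bar j+m)$, with all $|m_i|\le L$ and with $m_i=L$ for $i\notin I$.

For each $L$ there are $O(L^{n+1})$ such pairs $(I,m)$. We fix $(L,I,m)$, let $\cJ$ be the set of $j\in\cF$ for which this cell occurs, and abbreviate $a=\bar j+m$. The corresponding part of $\sigma_j*f_j$ is
\begin{equation}\label{piece}
(\sigma_j*\theta_{I,a})*\hh_{I,a}*F_j,\qquad\text{where}\quad F_j=\hh_{I,a}*f_j,\quad|F_j|\le W_j:=|\hh_{I,a}|*f .
\end{equation}
These parts sum to $\sigma_j*f_j$ in $L^2$.

In the singular case \eqref{span} forces $I\ne\emptyset$, and we claim that
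\begin{equation}\label{mult}
\text{$\cJ$ is a union of $O(L^n)$ $I$-separated sets.}
\end{equation}
Indeed, the cells of the finitely many $j\in\cJ$ with a given $\bar j_I$ have a common point $b$. By \eqref{parity}, each $\beta$ is congruent modulo $2$ to $0$ or to some $e_i$. So for each of these $j$, condition \eqref{span} provides $n$ vectors $\beta$ with $|x_\beta(j,b)|\le L$ which form the identity matrix modulo $2$. They are linearly independent over $\R$, so only $O(L^n)$ values of $j$ are possible. This is our only use of \eqref{parity}.

On a dyadic box of scale $a$ with upper corner $x$, we have $|D_{I,a}f_j|=|F_j(x)|$ and $E_af=W_j(x)$. Apply Proposition \ref{square} to common translates of $f$ and the $u_j$, and average the translation over a large dyadic cube. By Proposition \ref{stopping}(d) we obtain, for $I\ne\emptyset$ and each $I$-separated $\cJ'\subset\cJ$,
\begin{equation}\label{conv}
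\sum_{j\in\cJ'}\int_{\{W_j\le\lambda\}}|F_j|^2\lesssim\lambda\,\cE,\qquad\lambda\ge1 .
\end{equation}

\subsection*{The kernels}
From now on the exponents $c_0,C_0,C_1>0$ depend only on $\Delta$.

\begin{lemma}\label{kernels}
Let $A\ge1$ and let $l_0$ be large in terms of $A$ and $\Delta$. For $j\in\cJ$ we can write $\sigma_j*\theta_{I,a}=K_j+K_j'$, with both kernels supported where $|x_i|\lesssim2^{\bar j_i}+2^{a_i}$ for all $i$, so that:
\begin{itemize}
\item[(a)] $\|\sup_{j\in\cJ}|K_j|*|g|\|_p\lesssim L^{C_0-c_0A}\|g\|_p$ for $1+1/L\le p\le\infty$;
\item[(b)] $\|\widehat{K'_j}\|_\infty\lesssim L^{C_0A}2^{-nL/2}$, and $K'_j=0$ unless all $m_i<0$, in which case $I=[n+1]$.
\end{itemize}
\end{lemma}

\begin{proof}
We rescale $\bar j$ to $0$. Then $\sigma_j$ becomes a smooth density $\sigma$ on the graph of $P_j$ over $[-2,2]^n$, and $\theta_{I,a}$ becomes $\theta=\theta_{I,m}$.

Let $\Theta_m$ be the $L^1$ normalised characteristic function of the box $|x_i|\le C2^{m_i}$, with $C$ large. Let $\pi$ be a positive measure supported in a fixed ball. Then the maximal operator formed from all $(n+1)$-parameter dyadic dilates of $\pi*\Theta_m$ has $L^p$ norm
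\begin{equation}\label{shift}
O(L^{2n+2}\|\pi\|),\qquad p\ge1+1/L .
\end{equation}
By Minkowski's inequality it suffices to see this for a point mass. The operator is then dominated by a composition of $n+1$ one dimensional lacunary maximal operators with shifts $O(2^L)$. Each has weak type $(1,1)$ norm $O(L)$ \cite[Chapter II, \S5.10]{S}, and hence $L^p$ norm $O(L^2)$.

We prove (a) by majorising $|K_j|$ by such kernels. If $L=l_0$ we take $K'_j=0$, since $|\sigma*\theta|\lesssim\Theta_{L\mathbf 1}$. From now on $L>l_0$.

\emph{The case $\min m_i>-L$.} This occurs only for the singular integral, and it means that \eqref{span} fails for $L-1$. By linear algebra modulo $2$ there is $\varepsilon\in\{\pm1\}^n$ with $\varepsilon_1\cdots\varepsilon_n=-1$ and with $\varepsilon^\beta=1$ whenever $x_\beta(j,a)>-L$. The substitution $t_i\mapsto\varepsilon_it_i$ reverses the sign of the density. It moves the $i$-th coordinate of $(t,P_j(t))$ by $O(2^{m_i-L})$, for each $i\le n+1$. The mean value theorem gives $|\sigma*\theta|\lesssim2^{-L}|\sigma|*\Theta_m$.

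Let $Q$ be obtained from $P_j$ by deleting the coefficients of modulus less than $2^{-L}$. Each remaining coefficient is $c_\alpha$ times a power of $2$, so at most $(L+2)^{|\Delta|}$ polynomials $Q$ arise as $j$ varies. Since $m_{n+1}\ge-L$, we may replace $P_j$ by $Q$ in the majorant, after increasing $C$. Summing \eqref{shift} over $Q$ gives (a), with $K_j'=0$.

\emph{The case $\min m_i=-L$.} With the same $Q$, let $G=\det(\nabla^2Q)\prod_{i\le n}\partial_iQ$. This polynomial is nonzero for every nonzero $Q\in\cV_\Delta$. Indeed, if $t^\alpha$ is the lexicographically leading monomial of $Q$, then the coefficient of $t^{n\alpha}$ in $\det(t_it_k\partial_i\partial_kQ)$ is a nonzero multiple of
$$
\det(\alpha_i\alpha_k-\delta_{ik}\alpha_i)=(-1)^n\alpha_1\cdots\alpha_n(1-|\alpha|)\ne0 .
$$
By compactness some coefficient of $G$ has modulus $\gtrsim1$. Let $\eta=L^{-A}$. The sublevel set estimate for polynomials gives $|\{t\in[-2,2]^n:|G(t)|\le2\eta\}|\lesssim\eta^{c_0}$.

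Let $\zeta\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. Split $\sigma=\sigma'+\sigma''$, where $\sigma''$ carries the factor $\zeta(G/\eta)$. Then $|\sigma''*\theta|\lesssim\pi_Q*\Theta_m$, where the measure $\pi_Q$ depends only on $Q$ and has mass $O(\eta^{c_0})$. By \eqref{shift} we may put $\sigma''*\theta$ into $K_j$.

On the support of $\sigma'$ we have $|\det\nabla^2P_j|\gtrsim\eta$ and $|\partial_iP_j|\gtrsim\eta$, because $2^{-L}\ll\eta$. The derivatives of order $r$ of its density are $O(\eta^{-r})$. If $|\xi_{n+1}|\le c|\xi|$, the phase $\xi'\cdot t+\xi_{n+1}P_j(t)$ has gradient $\gtrsim|\xi|$. More generally the gradient is $\gtrsim\eta|\xi|$ whenever some $|\xi_k|\le c'\eta|\xi|$, with $c'$ small. Integration by parts gives, for every $r$,
\begin{equation}\label{nonstat}
|\widehat{\sigma'}(\xi)|\lesssim_r(\eta^2|\xi|)^{-r}\qquad\text{if }\min_k|\xi_k|\le c'\eta|\xi|\ \text{ or }\ |\xi_{n+1}|\le c|\xi| .
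\end{equation}

If $|\xi_{n+1}|>c|\xi|$, partition the density into $O(\eta^{-n})$ pieces supported on balls where $|\nabla P_j(t+v)-\nabla P_j(t)|\gtrsim\eta|v|$. Write the squared modulus of the Fourier transform of a piece as an integral in $(t,v)$, and integrate by parts in $t$. The result is $O(\eta^{-C}\int(1+|\xi||v|)^{-n-1}dv)$. Hence, for all $\xi$,
\begin{equation}\label{stat}
|\widehat{\sigma'}(\xi)|\lesssim\eta^{-C_0}|\xi|^{-n/2}.
\end{equation}

An index $i$ with $m_i=-L$ belongs to $I$, so $|\widehat\theta(\xi)|\lesssim\min(1,2^{-L}|\xi|)^M$. If all $m_k<-L/2$ we take $K'_j=\sigma'*\theta$, and (b) follows from \eqref{stat}.

Suppose instead that some $m_k\ge-L/2$. The region $|\xi|\le2^{3L/4}$ contributes $O(2^{(n+1)L-ML/4})=O(2^{-(n+2)L})$ to $\int|\widehat{\sigma'}\widehat\theta|$. Outside this region either \eqref{nonstat} applies or $2^{m_k}|\xi_k|\ge c'\eta2^{L/4}$. As $\theta^0$ and $\theta^1$ are Schwartz functions, there we have
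$$
|\widehat{\sigma'}(\xi)\widehat\theta(\xi)|\lesssim_r2^{-rL}(1+2^{-L}|\xi|)^{-n-2}\qquad\text{for every }r.
$$
Thus $\|\sigma'*\theta\|_\infty\lesssim2^{-(n+2)L}$, and so $|\sigma'*\theta|\lesssim2^{-L}\Theta_{L\mathbf 1}$. We put this term into $K_j$ as well and take $K'_j=0$.
\end{proof}

\subsection*{The contribution of $K_j$}
We need two standard vector valued facts. Let $1<p\le2$.

First, a family of positive operators whose maximal operator has norm $\Gamma$ on $L^p$ acts diagonally on $L^p(\ell^2)$ with norm at most $\Gamma$. This follows by interpolation between $\ell^p$ and $\ell^\infty$.

Secondly, for $I$-separated $\cJ'$,
\begin{equation}\label{LP}
\Bigl\|\sum_{j\in\cJ'}\hh_{I,\bar j+m}*v_j\Bigr\|_p\lesssim(p-1)^{-n-1}\Bigl\|\Bigl(\sum_{j\in\cJ'}|v_j|^2\Bigr)^{1/2}\Bigr\|_p .
\end{equation}
Indeed, the factors $\chi$ are covered by the first fact. For each $i\in I$ we use the adjoint of the one dimensional map $g\mapsto(\hh_k(-\cdot)*g)_{k\in\Z}$. This map is bounded on $L^2$ and satisfies H\"ormander's condition, so on Hilbert space valued $L^{p'}$ it has norm $O(p')$.

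Now consider $K_j*\hh_{I,a}*F_j$. The part of $F_j$ where $W_j>2^{(2n+3)L}$ contributes only on the $O(2^L)$-fold dilates of boxes of scale $a$ with mean larger than $2^{(2n+3)L}$. By Lemma \ref{boxes} their union has measure $O(2^{-L}\cE)$. This is summable over $(L,I,m)$, and we discard these sets.

Write the rest of $F_j$ as the sum of $F_j^k$ over $0\le k\le(2n+3)L$. Here $F_j^0$ is the restriction of $F_j$ to $\{W_j\le1\}$, and for $k\ge1$, $F^k_j$ is its restriction to $\{2^{k-1}<W_j\le2^k\}$. For $k\ge1$, Lemma \ref{boxes} shows that all the $F^k_j$ vanish outside one set of measure $O(2^{-k}\cE)$.

In the singular case we use \eqref{mult} to pass to an $I$-separated set $\cJ'$. Take $p=1+1/L$ if $k\ge1$, and $p=2$ if $k=0$. By \eqref{conv} and H\"older's inequality,
$$
\Bigl\|\Bigl(\sum_{j\in\cJ'}|F^k_j|^2\Bigr)^{1/2}\Bigr\|_p\lesssim(2^{-k}\cE)^{1/p-1/2}(2^k\cE)^{1/2}\lesssim\cE^{1/p}.
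$$
We then apply Lemma \ref{kernels}(a), in its vector valued form, and \eqref{LP}.

In the maximal case we have $\|\sup_j|F_j^k|\|_p\lesssim\cE^{1/p}$, with $p=1+1/L$ if $k\ge1$ and $p=\infty$ if $k=0$. We dominate $|\hh_{I,a}|$ by $M_s$ and apply Lemma \ref{kernels}(a).

In both cases we sum over $k$, and over the sets $\cJ'$ where they occur. Outside the discarded sets, the contribution of the $K_j$ for the given $(L,I,m)$ satisfies
\begin{equation}\label{first}
\|\cdot\|_*\lesssim L^{C_1-c_0A}.
\end{equation}

\subsection*{The contribution of $K'_j$}
Here $-L\le m_i<0$ for all $i$ and $I=[n+1]$, so $\cJ$ is $I$-separated. Let $Y_j$ be the set of $x$ for which the box $x-\operatorname{supp}\hh_{I,a}$ misses $\Omega_j$.

The function $K'_j*\hh_{I,a}*(F_j1_{Y_j^c})$ is supported in bounded dilates of the boxes of scale $\bar j$ which make up $\Omega_j$. These lie in $\{M_s1_\Omega>c\}$. This set has measure $O(\cE)$ and does not depend on $(L,m)$, and we discard it.

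Let $\Lambda=2^{nL}L^{-B}\ge1$. For $x\in Y_j$, the box $x-\operatorname{supp}\hh_{I,a}$ is covered by dyadic boxes of scale $\bar j-L\mathbf 1$ which lie outside $\Omega_j$ and have at most $2^{n+1}$ times its volume in total. The definition of $U_{j,L}$ therefore gives
$$
|F_j|\le|\hh_{I,a}|*(f1_{U_{j,L}^c})\le2^{n+1}\Lambda\qquad\text{on }Y_j .
$$
At points of $Y_j$ where $W_j>2^{n+2}\Lambda$, it follows that $|F_j|^2\lesssim\Lambda\,|\hh_{I,a}|*(f1_{U_{j,L}})$. At the other points we use \eqref{conv}. Together with Proposition \ref{stopping}(a) this gives
$$
\sum_{j\in\cJ}\int_{Y_j}|F_j|^2\lesssim\Lambda\,\cE+\Lambda\sum_j\int_{U_{j,L}}f\lesssim2^{nL}L^{1-B}\cE .
$$
The factor $2^{nL}$ is cancelled exactly by the decay in Lemma \ref{kernels}(b). In the singular case we apply \eqref{LP} with $p=2$. In the maximal case we bound the supremum by the $\ell^2$ sum. Outside the discarded set, the contribution of the $K'_j$ therefore satisfies
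\begin{equation}\label{second}
\|\cdot\|_*\le\cE^{-1/2}\|\cdot\|_2\lesssim L^{C_0A+(1-B)/2}.
\end{equation}

Choose $A$ so that the exponent in \eqref{first} is at most $-n-3$. Then choose $B$ so that the same holds in \eqref{second}. Finally choose $l_0$ as required in Proposition \ref{stopping} and Lemma \ref{kernels}. The bounds for the pieces \eqref{piece} can now be summed over the $O(L^{n+1})$ pairs $(I,m)$ and over $L\ge l_0$. This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\begin{proof}[Proof of Theorem \ref{local}]
Only \eqref{mult} has to be checked, now with a constant depending on $P$. Fix $b$, and consider $j\le0$ with $b\in\mathcal A_{j,L}$. If the vectors $\beta$ with $|x_\beta|\le L$ span $\R^2$, we count as before.

Otherwise they are multiples of one primitive vector. By \eqref{span} one of them, $\alpha\in\Delta_P$, has two odd entries. So $\alpha$ is not a vertex of the Newton polygon, the convex hull of $\Delta_P+[0,\infty)^2$. Write $\alpha=\sum\lambda_vv+\rho$, where the sum is a convex combination of vertices with all $\lambda_v>0$, and $\rho\ge0$. Then
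$$
-L\le x_\alpha=\sum\lambda_vx_v+\rho\cdot j+O_P(1),\qquad x_v\le L,\qquad\rho_ij_i\le0 .
$$
Hence each of these $x_v$ and each $\rho_ij_i$ is $O_P(L)$. If some $\rho_i>0$, then $\alpha$ and $e_i$ are linearly independent. If $\rho=0$, then two distinct vertices occur, and these are linearly independent. Either way two independent linear forms in $j$ are confined to intervals of length $O_P(L)$, which leaves $O_P(L^2)$ values of $j$.
\end{proof}

\end{document}
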